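\documentclass[twoside,10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lem}{\sc Lemma}
\newtheorem*{theoA}{\sc Theorem A}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\F{\mathbb{F}}
\def\LL{\mathbb{L}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\ts{\textstyle}
\def\und{\quad{\rm and}\quad}
\def\fz{\mathfrak{z}}
\def\fw{\mathfrak{w}}
\def\fy{\mathfrak{y}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\RR{\mathfrak{R}}
\def\be#1{\begin{equation}\label{#1}}
\def\ee{\end{equation}}
\def\Proof{\noindent{\it Proof.} }
\def\Ende{$\blacksquare$\medskip}

\begin{document}
\title{\sc Entire solutions of irrational order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\begin{center}{\sc Abstract}\end{center}
\begin{quote}
We determine which positive numbers occur as the order of growth of an entire solution to an algebraic differential equation of given order $n\ge2$. For $n=2$ these are exactly the rational numbers. For $n\ge 3$ every positive real number occurs, and a single equation with integer coefficients has entire solutions of all positive orders.
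\end{quote}}

\section{Introduction}

The algebraic differential equation
\be{ADE}P(z,f,f',\ldots,f^{(n)})=0,\ee
with $P\not\equiv0$ a polynomial over $\C$, has solutions of rational or infinite order of growth in all the classical cases. For linear equations this follows from Wiman--Valiron theory, see Laine~\cite{La}. For $n=1$ every meromorphic solution has finite order (Gol'dberg~\cite{Go}), and this order is a multiple of $\frac12$ or $\frac13$ (Eremenko~\cite{Er84}). For $n=2$, transcendental entire solutions have positive order (Zimogliad~\cite{Zi}). More is known for particular classes: homogeneous equations (Steinmetz~\cite{St80}), autonomous ones (Guillot~\cite{Gu}), and Hayman's equation, where a finite order is a multiple of $\frac12$ (Halburd and Wang~\cite{HW}, Zhang~\cite{Zh}). For $n=3$, Valiron~\cite{Va} found a transcendental entire solution of order zero. General accounts are given in \cite{Er82,Ha96,Ru}.

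Steinmetz~\cite{St16} showed that the transcendental solutions to Kecker's Hamiltonian system, which is a form of Painlev\'e's fourth equation, have characteristic between $C_1r^2$ and $C_2r^4$. He asked whether only the two extremes occur. We do not treat this particular system, but the question behind it: {\it which orders of growth does an algebraic differential equation permit at all?} We have found in the literature neither a solution of irrational order, nor a proof that general second order equations have none.

For entire solutions we give the complete answer. Let $\RR_n$ be the set of numbers $\rho\in(0,\infty)$ such that some equation (\ref{ADE}) of order at most $n$ has an entire solution of order of growth $\rho$. We will prove
\be{MAIN}\RR_2=\Q\cap(0,\infty)\und\RR_n=(0,\infty)\quad(n\ge3).\ee
Thus rationality is a theorem for all second order equations, and it fails completely one step later. For example, if $L_1,L_2,\ldots=3,7,18,47,\ldots$ are the Lucas numbers of even index, then
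\be{EXAMPLE}f(z)=\Big(1-\frac z2\Big)\prod_{k=1}^\infty\Big(1-\frac{z}{3^k+3^{-k}}\Big)^{L_k}\ee
solves a third order equation and has the irrational order $\log\frac{3+\sqrt5}2/\log 3=0.876\ldots$

The examples are constructed in Section~\ref{THIRD}. Like the entire function attached to the Hamiltonian in \cite{St16}, they have the form $\exp\int H\,dz$, where $H$ solves a second order equation. Sections~\ref{RESC} to \ref{REDUCTION} contain the proof of rationality for $n=2$. It starts with a re-scaling in the spirit of \cite{St16}, and ends with a contradiction to Malmquist's theorem.

\section{Notation and simple properties}

We use the notation of Nevanlinna theory as in \cite{Ha64}, and write
$$D=z\frac d{dz}.$$
Set $H=f'/f$. If $z,H,\ldots,H^{(n-1)}$ are algebraically dependent over $\C$, then $f$ solves a non-trivial equation (\ref{ADE}) that is homogeneous in $f,\ldots,f^{(n)}$. This holds because $H^{(j)}$ equals $f^{(j+1)}/f$ plus a polynomial in $f'/f,\ldots,f^{(j)}/f$.

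The only deep result we shall use is Malmquist's theorem~\cite{Mal}, combined with the classical reduction of first order equations without movable branch points. For proofs see \cite[\S\S1 and 4]{Er82}, and for the reduction also \cite{Mat}.

\begin{theoA}Let $s$ be a transcendental meromorphic function in $\C$ that solves a first order algebraic differential equation. Then there are a finite extension $\Bbbk$ of $\C(z)$ and an element $v$ with $\Bbbk(s,s')=\Bbbk(v,v')$, such that either
\be{RIC}Dv=q_2v^2+q_1v+q_0\quad(q_0,q_1,q_2\in\Bbbk)\ee
or else
\be{WEI}(Dv)^2=q\,(4v^3-g_2v-g_3)\quad(q\in\Bbbk,~g_2,g_3\in\C,~g_2^3\ne27g_3^2).\ee
\end{theoA}

\section{Solutions of prescribed order}\label{THIRD}

\subsection{An elliptic function of the second kind}
Set $a=\frac12(3+\sqrt5)$. The numbers $L_k=a^k+a^{-k}$ are positive integers, since $L_0=2$, $L_1=3$ and $L_{k+1}=3L_k-L_{k-1}$. Given any non-integer $\rho>0$ we set
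$$p=[\rho],\quad\tau=\rho^{-1}\log a,\quad\Lambda=\tau\Z+2\pi i\Z,$$
and consider
\be{KRON}K(u)=\sum_{k=-\infty}^\infty a^k\,\frac{e^{(p+1)(u-k\tau)}}{e^{u-k\tau}-1}.\ee
On compact sets the terms are $O(e^{(\rho-p-1)k\tau})$ as $k\to+\infty$, and $O(e^{(\rho-p)k\tau})$ as $k\to-\infty$. Thus $K$ is meromorphic in the plane, with simple poles exactly on $\Lambda$, and
\be{QUASI}K(u+2\pi i)=K(u),\quad K(u+\tau)=aK(u),\quad\mathop{\rm res}_{k\tau}K=a^k.\ee
Functions of this kind go back to Hermite and Kronecker. The right hand side of
\be{HDEF}H(z)=\frac{K(u)-K(-u)}{2\sinh u}\quad(z=2\cosh u)\ee
is even and $2\pi i$-periodic, hence $H$ is a meromorphic function of $z\in\C$. This substitution is the one used to construct solutions of order zero, see \cite{Va,BK}. The new point is that it may be combined with the multiplier $a$ without destroying the integrality of the residues.

Indeed, $H(z)\,dz=(K(u)-K(-u))\,du$, and so $H$ has a simple pole with residue $a^k+a^{-k}=L_k$ at
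$$\lambda_k=2\cosh k\tau\quad(k\ge1).$$
As $u\to0$ we have $H\sim u^{-2}\sim(z-2)^{-1}$, hence $z=2$ is a simple pole with residue $1$. At $u=\pi i$ the numerator in (\ref{HDEF}) vanishes, so that $H$ is regular at $z=-2$. There are no other poles. Therefore
$$f_\rho(z)=\exp\int_0^zH(t)\,dt$$
is entire, with a simple zero at $2$, zeros of multiplicity $L_k$ at $\lambda_k$, and no others.

\subsection{Order of growth and differential equation}

\begin{theo}\label{EXIST}For every non-integer $\rho>0$ the function $f_\rho$ satisfies
$$T(r,f_\rho)\asymp\log M(r,f_\rho)\asymp r^\rho,$$
and solves a homogeneous algebraic differential equation of order at most three. If $\rho$ is rational, it solves one of order at most two.\end{theo}

\Proof By (\ref{QUASI}) we have $K(u)=O(e^{\rho\Re u})$ and $K(-u)=O(1)$ on the ray $\Im u=\frac\pi2$, $\Re u\ge0$, and uniformly on the segments $\Re u=(k+\frac12)\tau$, $|\Im u|\le\pi$ $(k\ge0)$. We integrate $K(u)-K(-u)$ from $u=\frac\pi2i$ along the ray and then along the $k$th segment. This gives $\log|f_\rho|=O(e^{\rho k\tau})$ on the image of that segment, which is an ellipse with semi-axes $\asymp e^{k\tau}$. The Maximum Principle yields $\log M(r,f_\rho)=O(r^\rho)$. On the other hand, $L_k\asymp\lambda_k^\rho$ and $\lambda_{k+1}\asymp\lambda_k$ imply
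$$T(r,f_\rho)\ge N(r,1/f_\rho)\ge n(r/e,1/f_\rho)\ge{\rm const}\cdot r^\rho\quad(r\ge r_0).$$

Let $\mathcal E$ be the field of elliptic functions with respect to $\Lambda$; it has transcendence degree one over $\C$. By (\ref{QUASI}) it contains $K'(u)/K(u)$ and $K(u)K(-u)$. Hence the field $\mathcal E(e^u,K(u))$ contains $z$ and $H$, and is closed under $d/dz=(2\sinh u)^{-1}d/du$. Its transcendence degree is at most three, so $z,H,H',H''$ are algebraically dependent.

If $\rho=s/t$ with positive integers $s$ and $t$, then $K(u)^te^{-su}\in\mathcal E$. The transcendence degree is then at most two, and already $z,H,H'$ are algebraically dependent. \Ende

{\sc Remark.} For $0<\rho<1$, Hadamard's theorem shows that $f_\rho$ is the canonical product over its zeros; $\tau=\log3$ gives (\ref{EXAMPLE}). Its order is irrational, since no power of the unit $a$ is a positive power of $3$. We also note that $n(r,1/f_\rho)\,r^{-\rho}$ has no limit, so that no $f_\rho$ has completely regular growth.

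\subsection{One equation for all orders}

\begin{theo}\label{UNIV}There is an equation (\ref{ADE}) with integer coefficients that has, for every real $\rho>0$, an entire solution of order $\rho$.\end{theo}

\Proof The function $K$ has one simple pole in each period parallelogram, hence also one simple zero. Thus $h=K'/K$ is elliptic of order two with residues $\pm1$. It follows that $h'^2$ is a monic quartic polynomial in $h$, and
$$h''=2h^3+b_2h^2+b_1h+b_0$$
with constants $b_j$ depending on $\rho$. Consider the ten quantities
$$e^u,\quad K(\pm u),\quad h(\pm u),\quad h'(\pm u),\quad b_0,\quad b_1,\quad b_2.$$
Their derivatives with respect to $u$ are polynomials in the same quantities, with integer coefficients independent of $\rho$. Hence $z,H,H',\ldots,H^{(9)}$ are given by eleven rational functions over $\Q$ in ten variables. These do not depend on $\rho$, and their denominators are products of powers of $e^u$ and $e^{2u}-1$. They satisfy a non-trivial polynomial relation $Q=0$ with integer coefficients, which therefore holds for $H=f_\rho'/f_\rho$ and every non-integer $\rho$.

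For integers $\rho$ we take $f=\exp z^\rho$. Then $H=f'/f$ satisfies $zHH''+HH'-zH'^2=0$, and we multiply $Q$ by this expression. \Ende

\section{Rescaling}\label{RESC}

In this and the next two sections we assume that {\it $f$ is an entire function of finite irrational order $\rho$, which solves (\ref{ADE}) with $n=2$.} This will lead to a contradiction. We set
$$w=Df/f\und g=Dw/w.$$
Since $\C(z,f,f',f'')=\C(z,f,w,g)$, the differential equation may be written as
\be{PEQ}P(z,f,w,g)=0,\ee
where $P$ now denotes an irreducible polynomial.

\subsection{Peaks}The following lemma is a smooth version of the usual construction of P\'olya peaks.

\begin{lem}\label{PEAK}There are points $z_\nu\to\infty$ such that, with $r=|z_\nu|$ and $N=\log M(r,f)$,
$$\log|f(z_\nu)|=N=r^{\rho+o(1)},\quad w(z_\nu)=(\rho+o(1))N,\quad g(z_\nu)=O(1),$$
and $\log M(tr,f)=O(N)$ holds for every fixed $t\ge1$.\end{lem}

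\Proof The function $h(x)=\log\log M(e^x,f)-\rho x$ is continuous on some interval $x\ge x_0>0$, and $\limsup h(x)/x=0$. Given $0<\epsilon<1$, there are arbitrarily large $X$ such that
$$h(X)\ge-\epsilon X/10\und h(x)\le\epsilon(x+X)/10\quad(x\ge x_0).$$
Let $\chi(x)=\sqrt{1+(x-X)^2}$, and let $h-\epsilon\chi$ attain its maximum at $x^*$. Comparison with $x=X$ gives $h(x^*)\ge h(X)$ and $|x^*-X|\le(x^*+2X)/10+1$. For large $X$ this implies $|x^*-X|\le X/2$ and $|h(x^*)|\le\epsilon x^*$. With $r=e^{x^*}$ we have
$$\log M(re^s,f)\le N\psi(s),\quad\psi(s)=\exp\big(\rho s+\epsilon\chi(x^*+s)-\epsilon\chi(x^*)\big)\quad(s\ge x_0-x^*).$$
Here $\psi(s)\le e^{(\rho+1)|s|}$, $\psi(0)=1$, $|\psi'(0)-\rho|\le\epsilon$, and $0<\psi''(0)\le(\rho+1)^2+1$.

Let $z^*$ be a point of maximum modulus on $|z|=r$. Then $\log|f(z^*e^\zeta)|\le N\psi(\Re\zeta)$, with equality at $\zeta=0$. The terms of first and second order in $\zeta$ give
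$$w(z^*)=N\psi'(0)\und\Re\big(Dw(z^*)\zeta^2\big)\le N\psi''(0)(\Re\zeta)^2,$$
hence $|Dw(z^*)|\le N\psi''(0)$. Now let $\epsilon\to0$ and $X\to\infty$. \Ende

From now on the index $\nu$ is mostly suppressed, and the symbols $o$ and $O$ refer to $\nu\to\infty$. By $O(r^{-\infty})$ we denote a quantity that is $O(r^{-T})$ for every $T$. We fix the principal values of $\log z$, $\log w$ and $\log f$ at $z_\nu$, and obtain all roots from these by continuation.

\subsection{An algebraic function}

\begin{prop}\label{BRANCH}The functions $z,f,w$ are algebraically independent. Moreover, there are constants $\eta,A,R>0$, $c\in\C$, an integer $m\ge1$, and a bounded function
$$G(z,w,x)=\sum_{l=0}^\infty G_l(z,w)x^l,\quad G_l(z,w)=\sum_{i,j\in\frac1m\Z}g_{ijl}z^iw^j,$$
holomorphic in $z^{1/m}$, $w^{1/m}$ and $x$ on
\be{CONE}|z|>R,\quad|z|^{\rho-\eta}<|w|<|z|^{\rho+\eta},\quad|x|<|z|^{-A/m},\ee
with the following properties:
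\begin{itemize}
\item $P(z,x^{-m},w,G)\equiv0$, and $G\to c$ uniformly as $z\to\infty$;
\item $g_{ijl}=0$ unless $i+\rho j+\eta|j|\le Al/m$;
\item after passing to a sub-sequence, $g=G(z,w,f^{-1/m})$ holds near each $z_\nu$.
\end{itemize}\end{prop}

\Proof For the moment we regard $z,f,w$ as independent variables on the domain
$$\Omega:\quad|z|>R,\quad|z|^{\rho-\eta}<|w|<|z|^{\rho+\eta},\quad|f|>|z|^A.$$
We order the monomials $f^lz^iw^j$ first by $l$, and then by $i+\rho j$. Since $\rho$ is irrational, this is a total order. Given finitely many monomials, we can choose $\eta$ small and $A$ large, so that the quotient of any other one by the largest tends to zero uniformly as $z\to\infty$ on $\Omega$. In particular, any given non-zero polynomial in $z,f,w$ has no zeros on $\Omega$ if $\eta,A,R$ are suitably chosen. By Lemma~\ref{PEAK}, however, $(z_\nu,f(z_\nu),w(z_\nu))\in\Omega$ for large $\nu$. This proves the algebraic independence, and shows that $P$ has degree $d\ge1$ in $g$.

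We choose $\Omega$ so that the leading coefficient and the discriminant of $P$ with respect to $g$ have no zeros on $\Omega$. Since $\Omega$ is a Reinhardt domain with convex logarithmic image, the $d$ roots of $P$ are holomorphic functions of $z^{1/m},f^{1/m},w^{1/m}$ for $m=d!$. Along a sub-sequence, $g(z_\nu)$ is the value of one and the same root $G$, and tends to a limit $c$.

Dividing $P$ by its largest monomial in $z,f,w$ gives $P_0(g)+o(1)(1+|g|)^d$ as $z\to\infty$ on $\Omega$, with a polynomial $P_0\not\equiv0$. Hence $P_0(c)=0$. For any small circle about $c$ and all large $R$, no root of $P$ lies on this circle. Since the covering of $\Omega$ is connected, $G$ stays inside the circle. Thus $G$ is bounded and tends to $c$.

By Cauchy's estimate, every term $g_{ijl}z^iw^jf^{-l/m}$ of the Laurent series of $G$ is bounded on $\Omega$. This gives $l\ge0$ and $i+(\rho\pm\eta)j\le Al/m$ for the non-zero terms. Finally we set $x=f^{-1/m}$. \Ende

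\subsection{The limit function}\label{LIMITF}
We re-scale by $z=z_\nu e^\zeta$, so that $D=d/d\zeta$, and define $W$, $\phi$ and $y$ by
\be{SLOW}DW=WG_0(z,W),\quad D\phi=W,\quad y=e^{\phi/m},\ee
with initial values $W=w(z_\nu)$ and $\phi=\log f(z_\nu)$ at $\zeta=0$. Since $G_0\to c$, these functions exist on any given disc for large $\nu$, and
$$W/N\to\rho e^{c\zeta}\und\phi/N\to\Phi(\zeta)=1+\rho\int_0^\zeta e^{ct}\,dt$$
hold locally uniformly. The harmonic function $\Re\Phi$ is non-constant on $\C$, hence has a zero $\zeta_0$ of least modulus. We write $\Phi(\zeta_0)=i\theta$ and $\Delta=\{\zeta:|\zeta|<|\zeta_0|+1\}$. By Lemma~\ref{PEAK} there is a constant $C>0$ such that
\be{UPPER}\log|f(z_\nu e^\zeta)|\le CN\quad(\zeta\in\Delta).\ee

Since $\Phi'(\zeta_0)\ne0$, there is some $\epsilon>0$ such that, for large $\nu$, $\phi/N$ has a holomorphic inverse on the closed square with centre $i\theta$ and side $4\epsilon$. These inverses converge to the branch of $\Phi^{-1}$ with $i\theta\mapsto\zeta_0$, and take their values in a compact part of $\Delta$. We may thus use $\phi$ as a coordinate near $\zeta_0$.

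For any constant $B>0$ we set $\phi_*=B\log r+i\theta N$, and denote by $\sigma_B$ the arc
$$\sigma_B:\quad\phi=\phi_*+it,\quad-\epsilon N\le t\le\epsilon N.$$
Every point of $\sigma_B$ can be joined to $\zeta=0$ by a path of bounded length, contained in a fixed compact part of $\Delta$, on which
\be{PATH}|y|\ge r^{B/m}.\ee
To see this, follow the segment $[0,\zeta_0)$, where $\Re\Phi>0$, up to a fixed point close to $\zeta_0$. Then continue along a straight segment in the $\phi$-plane.

\section{Asymptotic expansions}

\subsection{A field of formal series}
Let $\fz$ and $\fw$ be indeterminates. By $\K$ we denote the set of formal series
$$\fb=\sum_{i,j\in\frac1m\Z}b_{ij}\fz^i\fw^j\quad(b_{ij}\in\C)$$
which, for every $T$, have only finitely many non-zero terms of {\it degree} $i+\rho j\ge-T$. The sum of these terms is denoted by $\fb^{[T]}$. Different monomials have different degrees, hence every $\fb\ne0$ has a unique leading term, whose degree we call $\deg\fb$. With the valuation $-\deg$, $\K$ is a complete field. By Proposition~\ref{BRANCH} the series $G_l(\fz,\fw)$ belong to $\K$, and $\deg G_0\le0$. In accordance with (\ref{SLOW}) we define the derivation
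$$D=\fz\frac\partial{\partial\fz}+G_0(\fz,\fw)\,\fw\frac\partial{\partial\fw}$$
on $\K$. It satisfies
\be{LOGREG}\deg D\fb\le\deg\fb.\ee

For a sequence $\beta=(\beta_\nu)$ of holomorphic functions on $\Delta$ we write $\beta\sim\fb$ if
$$\beta-\fb^{[T]}(z,W)=O(r^{-T})$$
holds locally uniformly for every $T$. Since $|z^iW^j|=r^{i+\rho j+o(1)}$, the usual rules apply.
\begin{itemize}
\item[(a)] Every $\fb\in\K$ is the expansion of some $\beta$. Take $\beta_\nu=\fb^{[T_\nu]}(z,W)$, where $T_\nu\to\infty$ sufficiently slowly.
\item[(b)] If $\beta\sim0$, then $\beta=O(r^{-\infty})$. If $\beta\sim\fb\ne0$, then $\beta$ is $1+o(1)$ times the leading term of $\fb$, evaluated at $(z,W)$.
\item[(c)] The functions $G_l(z,W)$, and likewise their partial derivatives with respect to $w$, have their Laurent series as expansions. Indeed, let $\delta=i+\rho j$. Cauchy's estimate gives $|g_{ijl}|\le C_l(2R)^{-\delta}$, and Proposition~\ref{BRANCH} gives $|j|=O(1+|\delta|)$. Thus the term with indices $i,j$ is at most $C_l(2R)^{-\delta}r^{\delta+o(1)(1+|\delta|)}$, uniformly in $i$ and $j$, and only $O(1+|\delta|)$ terms have degree in $[\delta,\delta+1]$.
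\item[(d)] Expansions may be added and multiplied. By (c), (\ref{SLOW}) and Cauchy's estimate, $\beta\sim\fb$ also implies $D\beta\sim D\fb$.
\end{itemize}

\subsection{A formal solution}
We adjoin one more indeterminate $\fy$, and extend $D$ to $\K((\fy^{-1}))$ by $D\fy=\fw\fy/m$. We are looking for a series
\be{FORMAL}\hat f=\fy^m\exp\Big(\sum_{k=1}^\infty\fc_k\fy^{-k}\Big)=\sum_{k=0}^\infty\fa_k\fy^{m-k}\quad(\fc_k,\fa_k\in\K,~\fa_0=1)\ee
such that $\hat w=D\hat f/\hat f$ satisfies
\be{FORMEQ}D\hat w=\hat w\,G(\fz,\hat w,\hat f^{-1/m}).\ee
Here $\hat f^{-1/m}=\fy^{-1}+\cdots$ and
$$\hat w=\fw+\sum_{k=1}^\infty\fb_k\fy^{-k},\quad\fb_k=(D-k\fw/m)\fc_k,$$
and $G_l(\fz,\hat w)$ is defined by Taylor expansion about $\fw$.

The terms free of $\fy$ in (\ref{FORMEQ}) agree by the definition of $D$. The coefficient of $\fy^{-k}$ gives an equation
$$\Big(D-\frac{k\fw}m-\frac{\partial(\fw G_0)}{\partial\fw}\Big)\fb_k={\rm an~element~of~}\K{\rm~determined~by~}\fc_1,\ldots,\fc_{k-1}.$$
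By (\ref{LOGREG}) and $\deg\fw=\rho>0$, the operator on the left and the operator $D-k\fw/m$ are invertible on $\K$ by means of Neumann series. Thus $\hat f$ exists. Since the substitution $(\fw,x)\mapsto(\hat w,\hat f^{-1/m})$ is a ring homomorphism on $\K((x))$, we also have
\be{PFORM}P(\fz,\hat f,\hat w,\hat g)=0\quad(\hat g=D\hat w/\hat w).\ee

\subsection{Asymptotics of the entire solution}

\begin{prop}\label{ASY}Given $k\ge1$, there are functions $\alpha_j\sim\fa_j$ $(0\le j\le k,~\alpha_0=1)$ with the following property. For every $T>0$ and all sufficiently large $B$,
\be{ASYF}f\,y^{k-m}=\sum_{j=0}^k\alpha_jy^{k-j}+O(r^{-T})\ee
holds uniformly on $\sigma_B$.\end{prop}

\Proof We choose $\gamma_j\sim\fc_j$, write $Y=1/y$, and set
$$\tilde\xi=\phi+\sum_{j=1}^k\gamma_jY^j,\quad\tilde w=D\tilde\xi,\quad\tilde x=e^{-\tilde\xi/m}=Y\exp\Big(-\frac1m\sum_{j=1}^k\gamma_jY^j\Big).$$
Then $\tilde\xi-\phi$, $\tilde w-W$ and $D\tilde w-DW$ are polynomials in $Y$ without constant term, whose coefficients have expansions. We choose $B_0>A/m$ so large that these polynomials are $o(1)$ for $|Y|\le r^{-B_0}$.

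Fix $\zeta$, and regard $Y$ as an independent variable in this disc. Then
$$E=D\tilde w-\tilde w\,G(z,\tilde w,\tilde x)$$
is holomorphic in $Y$, and is $O(N)$. By (\ref{FORMEQ}) and the rules (c) and (d), its Taylor coefficients of order at most $k$ have the expansion $0$. Cauchy's estimate for the remainder shows that, for $B>mB_0$,
$$E=O(\omega),\quad\omega=Nr^{(k+1)(B_0-B/m)},$$
holds on the paths (\ref{PATH}). We take $B$ so large that $Nr^{(A-B)/m}\to0$ and $\omega\le r^{-T-kB/m}$.

Near $\zeta=0$, the functions $\xi=\log f$ and $w$ solve the system
\be{SYS}D\xi=w,\quad Dw=w\,G(z,w,e^{-\xi/m}),\ee
and they continue to do so as long as the arguments of $G$ stay in (\ref{CONE}). On the tube $|\xi-\tilde\xi|+|w-\tilde w|\le1$ along any of our paths, Cauchy's estimate gives
$$\frac{\partial(wG)}{\partial w}=O(1)\und\frac{\partial(wG)}{\partial\xi}=O(Nr^{(A-B)/m})=o(1).$$
Thus (\ref{SYS}) has a bounded Lipschitz constant there. At $\zeta=0$ we have $|Y|=e^{-N/m}$, hence $|\xi-\tilde\xi|+|w-\tilde w|=O(r^{-\infty})$. The paths have bounded length, so Gronwall's Lemma shows that the solution stays in the tube, and that $\xi-\tilde\xi=O(\omega)$ holds on $\sigma_B$.

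Let $\alpha_j$ be the Taylor coefficients of $\exp\sum_{j\le k}\gamma_jY^j$ with respect to $Y$. Then $\alpha_j\sim\fa_j$ for $j\le k$, and $fy^{-m}=\sum_{j\le k}\alpha_jY^j+O(\omega)$ on $\sigma_B$. Since $|y|^k=r^{kB/m}$ on this arc, (\ref{ASYF}) follows. \Ende

\subsection{The series terminates}
So far we have considered $f$ only where it is large. We will now use that it is holomorphic, and satisfies (\ref{UPPER}), also on the other side of $\sigma_B$.

\begin{prop}\label{FINITE}The series $\hat f$ is a Laurent polynomial in $\fy$.\end{prop}

\Proof With $C$ and $\epsilon$ as in Section~\ref{LIMITF}, we set $\beta=2(C+1)/\epsilon^2$. Let $k$ be any integer such that
\be{KLARGE}\frac{(k-m)\epsilon}{2m}\ge C+1+\frac{\beta\epsilon^2}4,\ee
and suppose that $\fa_k\ne0$. We choose $T>|\deg\fa_k|$, and then $B$ according to Proposition~\ref{ASY}. In the coordinate $t=\phi-\phi_*$, the arc $\sigma_B$ is the segment from $-i\epsilon N$ to $i\epsilon N$, and $|y|=r^{B/m}e^{\Re t/m}$. We will estimate
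$$I=\int_{\sigma_B}f\,y^{k-m}e^{\beta t^2/N}\,dt$$
in two ways.

First we replace $\sigma_B$ by the other three sides of the rectangle $-\frac12\epsilon N\le\Re t\le0$, $|\Im t|\le\epsilon N$. On the horizontal sides we have $\Re t^2\le-\frac34\epsilon^2N^2$, so by (\ref{UPPER}) the integrand is at most
$$r^{O(1)}\exp\big(CN-{\ts\frac34}\beta\epsilon^2N\big)\le r^{O(1)}e^{-N}.$$
On the vertical side, by (\ref{KLARGE}), it is at most
$$r^{O(1)}\exp\Big(CN-\frac{(k-m)\epsilon N}{2m}+\frac{\beta\epsilon^2N}4\Big)\le r^{O(1)}e^{-N}.$$
Hence $I=O(r^{-\infty})$.

Secondly we insert (\ref{ASYF}). The error term contributes $O(\sqrt N\,r^{-T})$. For the terms with $j<k$ we move the path to $\Re t=-\gamma N$, where $\gamma=\min\{\epsilon/2,1/(2m\beta)\}$. The integrand $\alpha_jy^{k-j}e^{\beta t^2/N}$ is at most $r^{O(1)}e^{-3\beta\epsilon^2N/4}$ on the horizontal sides. On the vertical side it is at most
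$$r^{O(1)}\exp(\beta\gamma^2N-\gamma N/m)\le r^{O(1)}e^{-\gamma N/(2m)}.$$
These terms therefore contribute $O(r^{-\infty})$.

Finally, by (b), $\alpha_k$ is $1+o(1)$ times a monomial in $z$ and $W$. The logarithmic derivative of this monomial with respect to $t$ is $O(1/N)$. Thus
$$\int_{\sigma_B}\alpha_ke^{\beta t^2/N}\,dt=(1+o(1))\,i\sqrt{\pi N/\beta}\;\alpha_k\big|_{t=0}.$$
Altogether we obtain $|I|=\sqrt N\,r^{\deg\fa_k+o(1)}$, which contradicts the first estimate. \Ende

\section{Reduction to first order}\label{REDUCTION}

\subsection{A lemma on derivations}

\begin{lem}\label{DERIV}Let $\F\subset\LL$ be fields, where $\F$ is finitely generated and of transcendence degree two over $\C(z)$. Let $\vartheta$ be a derivation of $\LL$ that vanishes on $\C(z)$, but not on $\F$. Suppose that an infinite-dimensional $\C(z)$-subspace $V\subset\F$ is annihilated by a monic polynomial in $\vartheta$ with complex coefficients. Then $\F_0=\{h\in\F:\vartheta h=0\}$ is transcendental over $\C(z)$.\end{lem}

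\Proof Let $\partial_1,\partial_2$ be the partial derivatives on $\F$ with respect to a transcendence basis over $\C(z)$. Their common kernel $\Bbbk_0$ is the algebraic closure of $\C(z)$ in $\F$, and is a finite extension of $\C(z)$. On $\F$ we have $\vartheta=\mu_1\partial_1+\mu_2\partial_2$ with $\mu_1,\mu_2\in\LL$ and, say, $\mu_1\ne0$. Set $\mu=\mu_2/\mu_1$, and let $d$ be the degree of the given polynomial. By induction on the powers of $\vartheta$, the space $V$ is annihilated by an operator
\be{OPER}(\partial_1+\mu\partial_2)^d+{\rm terms~of~lower~order},\ee
with coefficients in $\LL$. We understand (\ref{OPER}) as a linear combination of the $\partial_1^i\partial_2^j$ with principal symbol $(\xi_1+\mu\xi_2)^d$.

Suppose that $\mu\notin\F$. Some automorphism of the algebraic closure $\overline\LL$ fixes $\F$ and moves $\mu$ to $\mu'\ne\mu$. It transforms (\ref{OPER}) into a second operator annihilating $V$, with symbol $(\xi_1+\mu'\xi_2)^d$. The two symbols are coprime, hence the ideal they generate contains every form of degree at least $2d-1$.

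We extend $\partial_1$ and $\partial_2$ to $\overline\LL$ in any way, and differentiate the two equations. It follows that every derivative of $h\in V$ of order at least $2d-1$ is a linear combination of derivatives of lower order, with coefficients independent of $h$. Hence the matrix $(\partial_1^i\partial_2^jh)$, with rows indexed by $(i,j)$ and columns by $h\in V$, has finite rank. In a shortest $\F$-linear relation between some of its columns, normalise one coefficient to be $1$. Differentiation then shows that all coefficients lie in $\Bbbk_0$. Thus $V$ spans a finite-dimensional space over $\Bbbk_0$, hence also over $\C(z)$, against our hypothesis.

Therefore $\mu\in\F$, and $\partial=\partial_1+\mu\partial_2$ is a derivation of $\F$ with kernel $\F_0$. Since $\vartheta=\mu_1\partial$ on $\F$, all $h\in V$ satisfy one and the same linear equation of order $d$ in $\partial$, with coefficients in $\LL$. The Wronskian of any $d+1$ elements of $V$ vanishes, so they are linearly dependent over $\F_0$. Thus $\F_0$ has infinite degree over $\C(z)$, and is not contained in $\Bbbk_0$. \Ende

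\subsection{A solution to a first order equation}
Let $\F=\C(z,f,w,g)$. It is a field of meromorphic functions in the plane, and has transcendence degree two over $\C(z)$ by Proposition~\ref{BRANCH}. Differentiating (\ref{PEQ}) shows that it is closed under $D$.

The elements $\fz,\hat f,\hat w$ are algebraically independent. Indeed, if $Q=\sum_{l\le n}f^lQ_l(z,w)$ with $Q_n\not\equiv0$, then the coefficient of $\fy^{mn}$ in $Q(\fz,\hat f,\hat w)$ is $Q_n(\fz,\fw)\ne0$. By (\ref{PFORM}) and Proposition~\ref{FINITE}, the assignment $(z,f,w,g)\mapsto(\fz,\hat f,\hat w,\hat g)$ thus defines an embedding
$$\F\to\K(\fy),\quad h\mapsto\hat h.$$
It commutes with $D$ on $z$, $f$ and $w$, hence on all of $\F$.

\begin{prop}\label{FIRST}There is a transcendental meromorphic function $s\in\F$ that solves a first order algebraic differential equation, such that $\hat s$ belongs to $\K$ and is algebraic over $\C(\fz,\fw)$.\end{prop}

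\Proof We apply Lemma~\ref{DERIV} with $\LL=\K(\fy)$ and $\vartheta=\fy\,\partial/\partial\fy$, and take for $V$ the span of $f,Df,D^2f,\ldots$ over $\C(z)$. All the $D^j\hat f$ are Laurent polynomials in $\fy$, with exponents in a fixed finite set $S$. They are therefore annihilated by $\prod_{l\in S}(\vartheta-l)$.

The coefficient of $\fy^m$ in $D^j\hat f$ has leading term $\fw^j$, by (\ref{LOGREG}). In a non-trivial linear combination over $\C(z)$, these coefficients contribute terms of pairwise different degrees, since $\rho$ is irrational. Thus the $D^jf$ are linearly independent, and $V$ has infinite dimension.

By Lemma~\ref{DERIV}, $\F_0=\{h\in\F:\hat h\in\K\}$ contains a transcendental function $s$. The field $\F_0$ is closed under $D$, and $f$ is transcendental over it, because $\hat f$ is transcendental over $\K$. Hence $\F_0$ has transcendence degree one over $\C(z)$, and $z,s,s'$ are algebraically dependent.

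Finally, there is a relation $\sum_{l\le n}f^lQ_l(z,w,s)=0$ with $Q_n\not\equiv0$. The coefficient of $\fy^{mn}$ in its image gives $Q_n(\fz,\fw,\hat s)=0$. \Ende

\subsection{Rational order}

\begin{theo}\label{RATIONAL}If an entire solution to a second order algebraic differential equation has finite order of growth, then this order is rational.\end{theo}

\Proof Otherwise Proposition~\ref{FIRST} applies, and we may use Theorem~A for the function $s$. After increasing $m$, which only enlarges $\K$, we may regard $\Bbbk$ as a field of convergent Laurent series in $z^{-1/m}$.

A meromorphic function in $\C$ that is algebraic over $\C(z)$ is rational. Hence $\Bbbk$ and $\C(z,s,s')$ are linearly disjoint over $\C(z)$, and our embedding extends to an embedding $\Bbbk(s,s')\to\K$ that commutes with $D$. Thus $v$ is a meromorphic function of $z^{1/m}$ for large $|z|$, and its image $\hat v\in\K$ is algebraic over $\C(\fz,\fw)$, but transcendental over $\C(\fz)$. We will show that $v$ has at most an algebraic singularity at infinity. Then the same is true for $s$, so that $s$ is rational, which is the desired contradiction.

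\smallskip
{\it The Riccati case} (\ref{RIC}). The series $\hat v$ involves $\fw$. Otherwise we could compare the powers of $\fw$ in an algebraic relation between $\fz$, $\fw$ and $\hat v$, and $\hat v$ would be algebraic over $\C(\fz)$. We subtract from $v$ the finitely many powers of $z$ which precede the first term involving $\fw$. This preserves the form of (\ref{RIC}), and we may assume that $\delta=\deg\hat v$ is irrational.

The $q_j$ have rational degrees, so the non-zero terms on the right hand side of (\ref{RIC}) have pairwise different degrees. By (\ref{LOGREG}) none of these exceeds $\delta$, that is,
$$\deg q_2\le-\delta,\quad\deg q_1\le0,\quad\deg q_0\le\delta.$$
Let $\kappa$ be the largest element of $\frac1m\Z$ below $\delta$. Then $z^{-\kappa}v=u_1/u_2$, where $(u_1,u_2)$ solves the linear system
$$Du_1=(q_1-\kappa)u_1+z^{-\kappa}q_0u_2,\quad Du_2=-z^\kappa q_2u_1.$$
Its coefficients are bounded at infinity, hence its solutions grow at most like a power of $|z|$ in every sector. Since $u_1/u_2$ is single-valued in $z^{1/m}$, the vector $(u_1,u_2)$ is multiplied by a constant after $m$ turns about infinity. For a suitable $\lambda\in\C$, the functions $z^{-\lambda}u_1$ and $z^{-\lambda}u_2$ are therefore meromorphic in $z^{-1/m}$ at infinity, and so is $v$.

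\smallskip
{\it The Weierstrass case} (\ref{WEI}). Here $q=(D\hat v)^2/e(\hat v)$, where $e(v)=4v^3-g_2v-g_3$ has simple zeros. If $\deg\hat v>0$, then (\ref{LOGREG}) gives $\deg q\le-\deg\hat v<0$. Otherwise $\hat v=v_0+\fb$ with $v_0\in\C$, $\fb\ne0$ and $\deg\fb<0$. Then $\deg D\hat v\le\deg\fb\le\deg e(\hat v)$, and again $\deg q<0$. In either case $\int_\infty^z\sqrt{q(t)}\,dt/t$ is a convergent power series in $z^{-1/(2m)}$. Since $v$ is non-constant, we have
$$v(z)=\wp\Big({\rm const}+\int_\infty^z\sqrt{q(t)}\,\frac{dt}t;\,g_2,g_3\Big),$$
which is meromorphic in $z^{-1/(2m)}$ at infinity. \Ende

\section{The possible orders of growth}

\subsection{The sets $\RR_n$}We may now prove (\ref{MAIN}).

\begin{theo}\label{SPECTRUM}A number $\rho\in(0,\infty)$ is the order of growth of an entire solution to some algebraic differential equation of order at most two if and only if it is rational. Every $\rho\in(0,\infty)$ is the order of growth of an entire solution to some equation of order at most three.\end{theo}

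\Proof Integers $\rho$ are realised by $\exp z^\rho$, and all other numbers by the functions $f_\rho$ of Theorem~\ref{EXIST}. The restriction for second order equations is Theorem~\ref{RATIONAL}. \Ende

{\sc Remark.} In particular, $f_\rho$ solves a second order equation if and only if $\rho$ is rational. Theorem~\ref{RATIONAL} also holds for meromorphic solutions with finitely many poles, as is seen by multiplying with a polynomial. Solutions with infinitely many poles are not covered, since the proof of Proposition~\ref{FINITE} uses that $f$ is holomorphic.

\subsection{Two open problems}The zeros of $f_\rho$ have unbounded multiplicities, and the construction depends on this. We do not know whether a component of an entire solution to a polynomial system $y'=V(z,y)$ can have irrational order. Nor do we know whether the lower order of an entire solution to (\ref{ADE}) can be smaller than its order.

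\begin{thebibliography}{99}\footnotesize

\bibitem{BK} S.~Bank and R.~Kaufman, On meromorphic solutions of first-order differential equations, {\it Comment. Math. Helv.} {\bf 51} (1976).

\bibitem{Er82} A.~Eremenko, Meromorphic solutions of algebraic differential equations, {\it Russian Math. Surveys} {\bf 37}:4 (1982), 61--95.

\bibitem{Er84} A.~Eremenko, Meromorphic solutions of first-order algebraic differential equations, {\it Funct. Anal. Appl.} {\bf 18} (1984), 246--248.

\bibitem{Go} A.~A.~Gol'dberg, On single-valued solutions of first-order differential equations (Russian), {\it Ukrain. Mat. Zh.} {\bf 8} (1956).

\bibitem{Gu} A.~Guillot, Meromorphic vector fields with single-valued solutions on complex surfaces, {\it Adv. Math.} {\bf 354} (2019).

\bibitem{HW} R.~Halburd and J.~Wang, All admissible meromorphic solutions of Hayman's equation, arXiv:1411.1796.

\bibitem{Ha64} W.~K.~Hayman, {\it Meromorphic Functions}, Clarendon Press, Oxford, 1964.

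\bibitem{Ha96} W.~K.~Hayman, The growth of solutions of algebraic differential equations, {\it Rend. Lincei Mat. Appl.} {\bf 7} (1996).

\bibitem{La} I.~Laine, {\it Nevanlinna Theory and Complex Differential Equations}, de Gruyter, Berlin, 1993.

\bibitem{Mal} J.~Malmquist, Sur les fonctions \`a un nombre fini de branches satisfaisant \`a une \'equation diff\'erentielle du premier ordre, {\it Acta Math.} {\bf 74} (1941).

\bibitem{Mat} M.~Matsuda, {\it First Order Algebraic Differential Equations}, Lecture Notes in Math. {\bf 804}, Springer, 1980.

\bibitem{Ru} L.~A.~Rubel, Some research problems about algebraic differential equations, {\it Trans. Amer. Math. Soc.} {\bf 280} (1983).

\bibitem{St80} N.~Steinmetz, \"Uber das Anwachsen der L\"osungen homogener algebraischer Differentialgleichungen zweiter Ordnung, {\it Manuscripta Math.} {\bf 32} (1980).

\bibitem{St16} N.~Steinmetz, An old new class of meromorphic functions, arXiv preprint, January 2016.

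\bibitem{Va} G.~Valiron, Sur une fonction enti\`ere d'ordre nul qui est solution d'une \'equation diff\'erentielle alg\'ebrique, {\it C. R. Acad. Sci. Paris} {\bf 180} (1925).

\bibitem{Zh} Y.~Zhang, On transcendental meromorphic solutions of Hayman's equation, arXiv:2211.10587.

\bibitem{Zi} V.~V.~Zimogliad, On the order of growth of entire transcendental solutions of second order algebraic differential equations (Russian), {\it Mat. Sb.} {\bf 85} (1971).

\end{thebibliography}

\end{document}
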